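\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}

\title{Absence of Blowup at the Boundary for Focusing Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions to the focusing wave equation on a smooth bounded domain with Dirichlet conditions cannot blow up at the boundary, in dimensions 2 and 3 and for every energy-subcritical power. For the energy-critical power, we show that singular points on the boundary are isolated and have bounded energy in a time-averaged sense.
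\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\Omega\subset\RR^d$, $d\in\{2,3\}$, be a bounded domain with smooth boundary. We study the Dirichlet problem
\begin{equation}\label{eqn:wave}
\begin{cases}
(\partial_t^2-\Delta)u=|u|^{p-1}u & \text{in } [0,T)\times\Omega,\\
u=0 & \text{on } [0,T)\times\partial\Omega
\end{cases}
\end{equation}
for real-valued $u$. Here $p>1$, and $p\le5$ if $d=3$. Set $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\HH:=H^1_0\times L^2(\Omega)$. By a \textit{solution} we mean a function with $u[\cdot]\in C([0,T);\HH)$ that satisfies Duhamel's formula and, if $d=3$, belongs to $L^5_{loc}([0,T);L^{10}(\Omega))$. The problem is locally well-posed in this class, see \cite{BLP} for $d=3$, and the energy
$$
E(u):=\int_\Omega e\,dx,\qquad e:=\frac12(\partial_tu)^2+\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1},
$$
is conserved.

It has been known since the work of Levine \cite{Lev}, Payne and Sattinger \cite{PS}, and Ball \cite{Ball} that large classes of solutions, including all those of negative energy, blow up in finite time. The proofs rest on a differential inequality for the $L^2$ norm and do not reveal where the singularity forms. For $T<\infty$, we call $x\in\overline\Omega$ \textit{regular} if there is a ball $B$ around $x$ such that $u[t]$ converges in $H^1\times L^2(B\cap\Omega)$ as $t\to T-$. The remaining points form the \textit{blowup set} $\Sing$. It is a closed subset of $\overline\Omega$, and it is nonempty if $T$ is the maximal time of existence.

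The basic question about its location is whether $\Sing$ can meet $\partial\Omega$. Under Neumann conditions it can, as is shown by the ODE blowup
$$
u(t,x)=c_p(T-t)^{-\frac2{p-1}},\qquad c_p^{p-1}=\frac{2(p+1)}{(p-1)^2}.
$$
Under Dirichlet conditions, the corresponding question for the heat equation has been studied for forty years. For the wave equation there is neither a comparison principle nor a smoothing effect, and a Dirichlet boundary reflects waves and may focus them. To the best of our knowledge, the question has been open for every power in dimensions $d\ge2$.

We answer it in the whole energy-subcritical range. Write $\Omega_\delta:=\{x\in\Omega:\dist(x,\partial\Omega)<\delta\}$.

\begin{theorem}\label{thm:main}
Let $d=2$ and $1<p<\infty$, or $d=3$ and $1<p<5$. Given $E_0\ge0$ and $T_0>0$, there exist $\delta,M>0$ with the following property. Every solution to \eqref{eqn:wave} on $[0,T)$ with $E(u)\le E_0$ and $T>T_0$ satisfies
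$$
\|u[t]\|_{H^1\times L^2(\Omega_\delta)}\le M\qquad\text{for all } t\in[T_0,T).
$$
If $T<\infty$, then $u$ extends as a solution to $[0,T+\delta)\times\Omega_\delta$. In particular, $\Sing$ is a compact subset of $\Omega$ and $\dist(\Sing,\partial\Omega)\ge\delta$.
\end{theorem}

At the critical power we obtain the following.

\begin{theorem}\label{thm:crit}
Let $d=3$, $p=5$, and let $u$ be a solution to \eqref{eqn:wave} on $[0,T)$ with $T<\infty$. Then every point of $\Sing\cap\partial\Omega$ is isolated in $\Sing$. Hence $\Sing$ is the union of a compact subset of $\Omega$ and a finite subset of $\partial\Omega$. Moreover, there exists $\delta>0$ such that
$$
\limsup_{\rho\to0+}\frac1\rho\int_{T-\rho}^T\|u[t]\|^2_{H^1\times L^2(\Omega_\delta)}\,dt<\infty.
$$
\end{theorem}

\subsection{Remarks}
\begin{itemize}
\item We assume neither convexity of $\Omega$, nor symmetry or a sign of $u$, nor a bound on the blowup rate. The constants $\delta$ and $M$ do not depend on the size of the initial data in $\HH$.

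\item By Theorem \ref{thm:main}, small backward lightcones with tip in $\{T\}\times\Sing$ do not touch the boundary. Thus the local theory of blowup in $\RR^d$, for instance the rates obtained in \cite{MZ03,MZ05,KSV}, applies to \eqref{eqn:wave}.

\item No further restriction on $\Sing$ should be expected, since in $\RR^d$ every nonempty compact set is a blowup set \cite{CMZ}.

\item The averages in Theorem \ref{thm:crit} are unbounded for the ODE blowup. In this averaged sense, a singularity on the boundary can only be of type II. We do not decide whether such singularities exist, and we do not treat dimensions $d\ge4$.
\end{itemize}

\subsection{Related results}
For $\partial_tu=\Delta u+|u|^{p-1}u$, boundary blowup was excluded by Friedman and McLeod \cite{FM} for nonnegative solutions in convex domains. Giga and Kohn \cite{GK} treated sign-changing solutions with subcritical powers in convex domains. Nonconvex domains proved to be much harder, see \cite{FI,MTZ}, and the subcritical case was completed only very recently \cite{Note,TypeI}. For certain supercritical powers, boundary blowup does occur \cite{dPMW}.

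For the wave equation, the description of blowup has been developed in the whole space. Antonini and Merle \cite{AM} found a Lyapunov functional in similarity coordinates, and Merle and Zaag \cite{MZ03,MZ05} determined the blowup rate for $p\le1+\frac4{d-1}$. This functional is not available for larger powers, where weaker upper bounds were proved in \cite{KSV,HZ}. We refer to \cite{Zaag} for a recent survey. The closest result to ours that we know of is one-dimensional. Merle and Zaag \cite{MZ12} showed that the origin is a characteristic point of every odd blowup solution, which excludes first blowup at the endpoint of a half-line. Their argument relies on the classification of self-similar profiles in one dimension.

\subsection{Outline}
As in \cite{GK}, we show that a scale-invariant local energy becomes small at each boundary point and conclude by the local theory. In three dimensions the latter rests on the Strichartz estimates of Burq, Lebeau, and Planchon \cite{BLP}.

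To obtain smallness, we combine the energy identity with Levine's multiplier $u$. Weighted combinations of this type go back to \cite{AM} and were written in physical coordinates in \cite{KSV}. There the weights are supported in the backward lightcone. Our weights are self-similar and extend outside the cone, which is possible because the solution exists on all of $\Omega$ up to time $T$. The resulting quadratic form cannot be coercive in the interior, because of the ODE blowup. However, on small spheres around a boundary point, $u$ vanishes on almost a hemisphere. The Poincar\'e inequality on these spheres supplies an additional positive term, and the main task is to find weights for which this term is large enough.

Section \ref{sec:prelim} collects preliminary estimates. Section \ref{sec:ineq} reduces the problem to a pointwise inequality for the weight. In Section \ref{sec:weights} we construct two explicit weights. The first covers $d=2$ and also $d=3$ with $p\le\frac92$, and the second covers $d=3$ with $\frac92\le p\le5$. The theorems are proved in Section \ref{sec:proof}.

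\subsection{Notation}
We set
$$
\beta:=2+\frac4{p-1},\qquad \gamma:=\beta-d.
$$
Thus $\gamma>0$ in the subcritical case and $\gamma=0$ if $d=3$, $p=5$. Given $x_0\in\partial\Omega$, we use polar coordinates $x=x_0+r\omega$, $\omega\in\mathbb S^{d-1}$, so that $|\nabla u|^2=u_r^2+r^{-2}|\nabla_\omega u|^2$. Subscripts $r,s,\dots$ denote partial derivatives. Functions are extended by zero outside $\Omega$. We abbreviate
$$
|\partial u|^2:=(\partial_tu)^2+|\nabla u|^2,\qquad H:=|\partial u|^2+\frac{u^2}{r^2}.
$$
Implicit constants may depend on $\Omega$, $p$, $E_0$, and $T_0$, but not on $u$ or $x_0$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local theory}
Let $v$ solve $(\partial_t^2-\Delta)v=g$ with Dirichlet conditions on an interval $I=[0,L]$, $L\le2$. Put $\|v\|_X:=\|v[\cdot]\|_{L^\infty(I;\HH)}$ if $d=2$, and add $\|v\|_{L^5(I;L^{10})}$ to this norm if $d=3$. Then
\begin{equation}\label{eqn:strichartz}
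\|v\|_X\lesssim\|v[0]\|_\HH+\|g\|_{L^1(I;L^2)}.
\end{equation}
For $d=2$ this is the energy estimate. For $d=3$ it follows from the Strichartz estimate in \cite[Section 2]{BLP} and Minkowski's inequality.

\begin{lemma}\label{lem:local}
There exists $\epsilon_0>0$ with the following property. If $0<\rho\le1$ and $\mathbf v\in\HH$ is supported in a ball of radius $8\rho$ and satisfies $\rho^\gamma\|\mathbf v\|_\HH^2\le\epsilon_0$, then \eqref{eqn:wave} has a solution $v$ on $[0,2\rho]$ with $v[0]=\mathbf v$ and $\|v\|_X\lesssim\|\mathbf v\|_\HH$.

Furthermore, two solutions whose data agree on $\Omega\cap\{|x-x_1|<R\}$ agree in the cone $\{|x-x_1|<R-t\}$ as long as both exist.
\end{lemma}

\begin{proof}
Let $I=[0,2\rho]$ and consider functions that are supported, at time $t$, in the concentric ball of radius $8\rho+t$. The Duhamel map preserves this property. By H\"older's inequality, together with Sobolev's inequality if $d=2$, such functions satisfy
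$$
\|v\|_{L^p(I;L^{2p})}^p\lesssim\rho^{\gamma(p-1)/2}\|v\|_X^p.
$$
With $N(v):=|v|^{p-1}v$ we have
\begin{equation}\label{eqn:nonlin}
\|N(v)-N(\tilde v)\|_{L^1L^2}\lesssim\big(\|v\|_{L^pL^{2p}}+\|\tilde v\|_{L^pL^{2p}}\big)^{p-1}\|v-\tilde v\|_{L^pL^{2p}}.
\end{equation}
Hence, by \eqref{eqn:strichartz}, the Duhamel map is a contraction on a ball of radius $C\|\mathbf v\|_\HH$ in $X$ if $\epsilon_0$ is small.

Now let $v,\tilde v$ be two solutions and let $K$ be the cone. By finite speed of propagation for the linear equation, $v-\tilde v$ agrees on $K$ with the solution for zero data and forcing $1_K(N(v)-N(\tilde v))$. On a short time interval, \eqref{eqn:strichartz} and \eqref{eqn:nonlin} show that this solution vanishes. Iteration gives the claim.
\end{proof}

\subsection{The angular Poincar\'e inequality}

\begin{lemma}\label{lem:poincare}
For every $\mu<d-1$ there exists $r_0>0$ such that
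$$
\int_{\mathbb S^{d-1}}|\nabla_\omega v|^2d\omega\ge\mu\int_{\mathbb S^{d-1}}v^2d\omega
$$
for all $x_0\in\partial\Omega$, all $v\in H_0^1(\Omega)$, and almost all $r\in(0,r_0)$. In particular, we have Hardy's inequality $\|v/r\|_{L^2}\lesssim\|\nabla v\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be the outer normal at $x_0$. Since $\partial\Omega$ is smooth and compact, $(x-x_0)\cdot\mathbf n\le Cr^2$ on $\Omega$, uniformly in $x_0$. So the restriction of $v$ to the sphere of radius $r$ is supported in the cap $\{\omega\cdot\mathbf n\le Cr\}$. As $r\to0$, the first Dirichlet eigenvalue of this cap converges to that of the hemisphere, which is $d-1$. Hardy's inequality follows by using the usual Poincar\'e inequality for $r\ge r_0$.
\end{proof}

\subsection{An averaged bound}
From now on, $u$ is a solution on $[0,T)$ with $E(u)\le E_0$ and $T>T_0$. We set $\tau:=\min\{1,T_0/4\}$, fix $t_1\in[T_0/2,T)$, and use the backward time
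$$
s:=t_1-t\in[0,2\tau].
$$
The equation has the same form in $s$ as in $t$. All constants will be independent of $t_1$. The next estimate is a form of Levine's argument \cite{Lev}.

\begin{lemma}\label{lem:levine}
We have
$$
\int_0^\tau s^\beta\int_\Omega\big(|\partial u|^2+|u|^{p+1}\big)dx\,ds\lesssim1.
$$
\end{lemma}

\begin{proof}
The function $y(s):=\frac12\|u(s)\|_{L^2}^2$ satisfies
$$
y''+\frac{p+3}2E(u)=\int_\Omega\Big(\frac{p+7}4u_s^2+\frac{p-1}4|\nabla u|^2+\frac{p-1}{2(p+1)}|u|^{p+1}\Big)dx.
$$
Multiply by $\eta(s):=s^\beta(2\tau-s)^\beta$ and integrate over $[0,2\tau]$. Since $\beta>2$, integration by parts produces no boundary terms. Moreover, $|\eta''|\lesssim\eta^{1-2/\beta}=\eta^{2/(p+1)}$. Therefore
$$
\int_0^{2\tau}\!\!\int_\Omega\eta\big(|\partial u|^2+|u|^{p+1}\big)dx\,ds\lesssim1+\int_0^{2\tau}\!\!\int_\Omega\big(\eta|u|^{p+1}\big)^{\frac2{p+1}}dx\,ds,
$$
and Young's inequality absorbs the last term.
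\end{proof}

\section{The weighted energy inequality}\label{sec:ineq}

\subsection{The identity}
Fix $x_0\in\partial\Omega$.

\begin{defn}
A function $f=f(s,r)$ is called a \textit{weight} if $f$ and $F:=f_s$ are nonnegative and locally Lipschitz on $(0,\infty)\times\RR^d$, and the following conditions hold for $0<s\le1$. First, $f+rF\lesssim1$. Second, $f(0+,r)=0$ for $r>0$. Third, for every $r_0>0$ we have $F\le C_{r_0}s^\beta$ on $\{r\ge r_0\}$.
\end{defn}

Given a weight and a number $a\ge\frac2{p-1}$, we put $b:=2a+2$ and define
\begin{align}
\mathcal E(s)&:=\int_\Omega\big(bfe+aFuu_s\big)dx,\nonumber\\
\mathcal B&:=F\big[(2a+1)u_s^2+|\nabla u|^2\big]-bf_ru_su_r+au\big(F_su_s-F_ru_r\big).\label{eqn:B}
\end{align}

\begin{lemma}\label{lem:identity}
For $0<s_1<s_2\le\tau$ we have
$$
\int_{s_1}^{s_2}\int_\Omega\mathcal B\,dx\,ds\le\mathcal E(s_2)-\mathcal E(s_1).
$$
\end{lemma}

\begin{proof}
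Multiplying the equation by $fu_s$ and by $Fu$ yields
\begin{align*}
\frac d{ds}\int_\Omega fe\,dx&=\int_\Omega\big(Fe-f_ru_su_r\big)dx,\\
\frac d{ds}\int_\Omega Fuu_s\,dx&=\int_\Omega\Big(F\big(u_s^2-|\nabla u|^2+|u|^{p+1}\big)+u\big(F_su_s-F_ru_r\big)\Big)dx.
\end{align*}
There are no boundary terms, because both multipliers vanish on $\partial\Omega$. For our class of solutions, these identities hold in integrated form. Indeed, $N(u)\in L^1L^2$, so the corresponding linear identities follow by approximating the data and the forcing, and $N(u)u_s=\partial_s|u|^{p+1}/(p+1)$. Consequently,
$$
\mathcal E'=\int_\Omega\Big(\mathcal B+\frac{a(p-1)-2}{p+1}F|u|^{p+1}\Big)dx,
$$
and the last term is nonnegative.
\end{proof}

\subsection{A positivity criterion}
We call a density $\mathcal R$ \textit{negligible} if
$$
\int_{s_1}^{s_2}\int_\Omega\mathcal R\,dx\,ds=\Big[\int_\Omega Zu^2dx\Big]_{s=s_1}^{s=s_2}
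$$
for all $0<s_1<s_2\le\tau$, where $Z=Z(s,r)$ satisfies $|Z|\lesssim r^{-2}$ and $Z(0+,r)=0$ for $r>0$. We write $\equiv$ for equality up to negligible terms.

\begin{prop}\label{prop:criterion}
Suppose that, for some $\mu\in(0,d-1)$ and some density $\mathcal P\ge0$,
$$
\mathcal B\equiv F\Big(\mathcal P+\frac{|\nabla_\omega u|^2-\mu u^2}{r^2}\Big).
$$
Then
$$
\int_0^{\tau/2}\int_\Omega F\Big(\mathcal P+\frac{|\nabla_\omega u|^2+u^2}{r^2}\Big)dx\,ds\lesssim1.
$$
\end{prop}

\begin{proof}
We use Lemma \ref{lem:poincare} with a constant between $\mu$ and $d-1$. Since $F$ is radial and $F\lesssim s^\beta$ for $r\ge r_0$, there exist $c,C>0$ such that
$$
\int_\Omega F\,\frac{|\nabla_\omega u|^2-\mu u^2}{r^2}dx\ge c\int_\Omega F\,\frac{|\nabla_\omega u|^2+u^2}{r^2}dx-Cs^\beta\|u(s)\|_{L^2}^2.
$$
By Lemma \ref{lem:levine}, the integral of the last term over $[0,\tau]$ is bounded.

It remains to control the contributions at $s_1$ and $s_2$ from Lemma \ref{lem:identity} and from the negligible terms. By Lemma \ref{lem:levine}, we can choose $s_2\in[\tau/2,\tau]$ with $\int_\Omega(|\partial u|^2+|u|^{p+1})dx\lesssim1$ at $s=s_2$. By Hardy's inequality, $\mathcal E(s_2)$ and $\int_\Omega Zu^2dx$ at $s=s_2$ are then bounded.

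The functions $f$, $rF$, and $r^2Z$ are bounded and tend to zero pointwise as $s\to0$. Since $t_1<T$, the functions $|\partial u|^2$, $|u|^{p+1}$, and $u^2/r^2$ converge in $L^1(\Omega)$ as $s\to0$. Hence the contributions at $s_1$ tend to zero as $s_1\to0$.
\end{proof}

\section{Construction of the weights}\label{sec:weights}

\subsection{The scale-invariant weight}
In this subsection we prove the following estimate.

\begin{prop}\label{prop:first}
Let $d=2$, or let $d=3$ and $p\le\frac92$. Then
$$
\int_0^{\tau/2}s^{\gamma}\int_{r<8s}H\,dx\,\frac{ds}s\lesssim1.
$$
\end{prop}

We take $a=\frac2{p-1}$, so that $b=\beta=\gamma+d$. Set
$$
n:=d+1,\qquad\Lambda:=\sqrt{1+\gamma},\qquad z:=\frac s{\Lambda r},\qquad\nu(z):=n\max\{1-z,0\},\qquad\theta:=\frac\nu{\gamma+\nu},
$$
and define
$$
f:=s^\gamma h(z),\qquad h(z):=\begin{cases}z^n\exp(n(1-z))&\text{if }z\le1,\\1&\text{if }z\ge1.\end{cases}
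$$
Since $zh'=\nu h$, we have
\begin{equation}\label{eqn:F}
F=(\gamma+\nu)\frac fs\simeq s^{\gamma-1}\min\{1,z\}^n,\qquad f_r=-\nu\frac fr=-\Lambda z\theta F.
\end{equation}
As $\gamma>0$ and $\gamma-1+n=\beta$, the function $f$ is a weight. We also introduce
$$
w:=u_s+\frac asu,\qquad q:=1+2z-nz^2,\qquad Y:=bz\theta,\qquad G:=\begin{cases}\theta\,[n+(1+\gamma)q]&\text{if }z\le1,\\n/z&\text{if }z>1.\end{cases}
$$

\begin{lemma}\label{lem:reduction}
We have
$$
\mathcal B\equiv F\Big[(2a+1)w^2+\Lambda Ywu_r+u_r^2-\frac{aG}\Lambda\,\frac{uw}r+\frac{|\nabla_\omega u|^2}{r^2}\Big].
$$
\end{lemma}

\begin{proof}
Substituting $u_s=w-au/s$ in \eqref{eqn:B} gives
\begin{align*}
\mathcal B={}&F\big[(2a+1)w^2+|\nabla u|^2\big]-bf_rwu_r\\
&+a\Big(F_s-\frac{bF}s\Big)uw-a\,\partial_r\Big(F-\frac{bf}s\Big)uu_r-\partial_s\Big(\frac{a^2F}su^2\Big).
\end{align*}
By \eqref{eqn:F}, the last term is negligible and $-bf_r=\Lambda YF$. With $k(z):=z\nu'+\nu(\nu-d)$ we compute
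$$
F_s-\frac{bF}s=\big[z\nu'-(\gamma+\nu)(n-\nu)\big]\frac f{s^2},\qquad\partial_r\Big(F-\frac{bf}s\Big)=-\frac{kf}{sr}.
$$

The function $K:=kf/(sr^2)$ is homogeneous of degree $\gamma-3$ in $(s,r)$, and $d+1+\gamma-3=2a$. By Euler's relation,
$$
2Ku(ru_r+sw)=\partial_s(sKu^2)+\operatorname{div}_x\big((x-x_0)Ku^2\big).
$$
This is negligible, because $k$ is bounded and $sK=kf/r^2$. The jump of $k$ at $z=1$ is harmless: the identity holds for every smooth function of $z$ that vanishes for large $z$ in place of $k$, and its integrated form passes to the limit by dominated convergence.

We may therefore replace $aKu\,ru_r$ by $-aKu\,sw$. The total coefficient of $uw$ becomes
$$
-\frac{af}{s^2}\big[-z\nu'+(\gamma+\nu)(n-\nu)+\Lambda^2z^2k\big].
$$
For $z>1$ the bracket equals $\gamma n$. For $z<1$ we have $-z\nu'=n-\nu=nz$ and $k=-nz+\nu(1-nz)$, so the bracket equals
$$
z\Big(n\nu+(1+\gamma)\big[n(1-z^2)+\nu z(1-nz)\big]\Big)=z\nu\,[n+(1+\gamma)q].
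$$
In both cases it is $z(\gamma+\nu)G$. Since $z(\gamma+\nu)f/s^2=F/(\Lambda r)$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:algebra}
Under the assumptions of Proposition \ref{prop:first},
$$
\sup_{z>0}\Big(\Lambda^2Y^2+\frac{a^2G^2}{(d-1)\Lambda^2}\Big)<4(2a+1).
$$
\end{lemma}

\begin{proof}
\textbf{The case $d=3$.} Here $2a=1+\gamma$, $b=3+\gamma$, and $\gamma=\frac{5-p}{p-1}\ge\frac17$. We have to show that
$$
\sup_{z>0}\big(G^2+8Y^2\big)<\ell^2,\qquad\ell:=\Big(32\,\frac{2+\gamma}{1+\gamma}\Big)^{1/2}.
$$
For $z>1$ this is clear, since $Y=0$ and $G\le4$. By continuity, it suffices to prove a strict inequality for each $z\in[0,1]$. There we have the identity of vectors in $\RR^2$
$$
(\gamma+\nu)\big(G,\sqrt8\,Y\big)=\nu\big(4+q,3\sqrt8\,z\big)+\gamma\nu\big(q,\sqrt8\,z\big),
$$
and
\begin{align*}
(4+q)^2+72z^2&=25+20z+36z^2-16z^3(1-z)\le(5+4z)^2=(9-\nu)^2,\\
q^2+8z^2&=(1+2z)^2-16z^3(1-z)\le(1+2z)^2.
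\end{align*}
Since $\nu(1+2z)\le\frac92$, the triangle inequality gives
\begin{equation}\label{eqn:triangle}
(\gamma+\nu)\Big(\sqrt{G^2+8Y^2}-\ell\Big)\le\nu(9-\ell-\nu)-\gamma\Big(\ell-\frac92\Big)\le\frac{(9-\ell)^2}4-\gamma\Big(\ell-\frac92\Big).
\end{equation}
Now $32<\ell^2\le60$, so that $\ell\in[5,\frac{31}4]$. On this interval,
$$
\ell^2-32<9\Big(\ell-\frac92\Big)\qquad\text{and}\qquad9(9-\ell)^2<4(64-\ell^2).
$$
Indeed, by convexity it is enough to check the two endpoints. Since $\gamma(\ell^2-32)=64-\ell^2$, we obtain
$$
\gamma\Big(\ell-\frac92\Big)>\frac{64-\ell^2}9>\frac{(9-\ell)^2}4.
$$
Thus the right-hand side of \eqref{eqn:triangle} is negative.

\textbf{The case $d=2$.} Here $2a=\gamma$ and $b=2+\gamma$. With $\kappa:=\frac\gamma{1+\gamma}$, we have to show that $\sup_{z>0}(\kappa^2G^2+4Y^2)<16$. For $z>1$ we have $Y=0$ and $G\le3$. For $z\in[0,1]$,
$$
(\gamma+\nu)(\kappa G,2Y)=\nu(3\kappa,4z)+\gamma\nu(q,2z).
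$$
Since $q^2+4z^2=1+4z+2z^2-12z^3+9z^4\le(1+2z)^2$, the second vector has length at most $\gamma\nu(1+2z)\le\frac{27}8\gamma$. For the first we use $\sqrt x\le4+\frac18(x-16)$ and $1-z^2\ge1-z$, which yield
$$
\nu\sqrt{9\kappa^2+16z^2}\le4\nu+\frac38(1-z)\big(9\kappa^2-16(1-z)\big)\le4\nu+\frac{243}{512}\kappa^4\le4\nu+\frac\gamma2.
$$
Altogether, $(\gamma+\nu)\sqrt{\kappa^2G^2+4Y^2}\le4\nu+\frac{31}8\gamma<4(\gamma+\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Choose $\mu\in(0,d-1)$ so that Lemma \ref{lem:algebra} remains true with $\mu$ in place of $d-1$. By Lemma \ref{lem:reduction}, the hypothesis of Proposition \ref{prop:criterion} holds with
$$
\mathcal P=\Big(u_r+\frac{\Lambda Y}2w\Big)^2+\mu\Big(\frac ur-\frac{aG}{2\mu\Lambda}w\Big)^2+\Big(2a+1-\frac{\Lambda^2Y^2}4-\frac{a^2G^2}{4\mu\Lambda^2}\Big)w^2\gtrsim w^2+u_r^2.
$$
For $r<8s$ we have $F\simeq s^{\gamma-1}$ and $|u_s|\le|w|+8a|u|/r$. This gives the stated bound.
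\end{proof}

\subsection{Powers close to the critical one}
The weight above degenerates as $p\to5$. We now use a weight that is homogeneous of degree zero and constant inside the lightcone.

\begin{prop}\label{prop:second}
Let $d=3$ and $\frac92\le p\le5$. Then
$$
\int_0^{\tau/2}\int_{2s\le r\le64s}H\,\frac{dx\,ds}r\lesssim1.
$$
\end{prop}

\begin{proof}
We take $a=\frac47\ge\frac2{p-1}$, so that $b=\frac{22}7\ge\beta$. Observe that
$$
\cos\frac{8\pi}{21}=\sin\frac{5\pi}{42}>0.373-\frac{0.373^3}6>0.364>\frac4{11}=\frac a{a+1}.
$$
Hence we can fix $m$ slightly smaller than $\frac{21}8$ such that
\begin{equation}\label{eqn:m}
\mu:=a^2m^2-\frac14\in(0,2),\qquad\cos\frac\pi m>\frac a{a+1}.
\end{equation}
Let $\Phi(\alpha):=\sin^b(m\alpha)$ for $0\le\alpha\le\frac\pi m$ and $\Phi(\alpha):=0$ for $\alpha>\frac\pi m$. For $\sigma:=s/r<1$ we write $\sigma=\sin\alpha$ and define $f:=\int_0^\alpha\Phi$. For $\sigma\ge1$ we extend $f$ by its constant value $\int_0^{\pi/m}\Phi$. Then
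$$
F=\frac{\phi(\sigma)}r,\qquad f_r=-\sigma F,\qquad\text{where }\phi(\sigma):=\frac{\Phi(\alpha)}{\cos\alpha}.
$$
Since $\phi$ is supported in $[0,\sin\frac\pi m]$ and $\phi\lesssim\sigma^b$, the function $f$ is a weight.

We regard $U:=r^{1/2}u$ as a function of $(\xi,\sigma,\omega)$, where $\xi:=\log r$. With $V:=U_\xi-\frac12U$ we have
$$
r^{3/2}u_s=U_\sigma,\qquad r^{3/2}u_r=V-\sigma U_\sigma,\qquad dx\,ds=r^4d\xi\,d\sigma\,d\omega.
$$
Suppose that $c=c(\sigma)$ is $C^1$, supported in $[0,\sin\frac\pi m]$, and $c(0)=0$. Then $r^{-4}\partial_\sigma(cU^2)$ and $r^{-4}\partial_\xi(cU^2)$ are negligible, with $Z=c/r^2$ and $Z=\sigma c/r^2$, respectively. All total derivatives discarded below are of this form.

Inserting the new variables in \eqref{eqn:B} gives
\begin{align*}
r^4\mathcal B={}&\phi\big[(2a+1)(1-\sigma^2)U_\sigma^2+2a\sigma U_\sigma V+V^2+|\nabla_\omega U|^2\big]\\
&+a\big[(1-\sigma^2)\phi'-\sigma\phi\big]UU_\sigma+a(\sigma\phi)'UV.
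\end{align*}
We use $V^2=U_\xi^2+\frac14U^2-\frac12\partial_\xi(U^2)$ and
$$
2\sigma\phi U_\sigma V+(\sigma\phi)'UV=2\sigma\phi U_\sigma U_\xi-\frac12\partial_\sigma(\sigma\phi U^2)+\frac12\partial_\xi\big((\sigma\phi)'U^2\big).
$$
Passing from $\sigma$ to $\alpha$ and noting that $\Phi'(\alpha)=(1-\sigma^2)\phi'-\sigma\phi$, we find
$$
\mathcal B\equiv\frac1{r^4\cos\alpha}\Big(\Phi\Big[(2a+1)U_\alpha^2+2a\tan\alpha\,U_\alpha U_\xi+U_\xi^2+\frac{U^2}4+|\nabla_\omega U|^2\Big]+a\Phi'UU_\alpha\Big).
$$

On $(0,\frac\pi m)$, set $\lambda:=m\cot(m\alpha)$ and $W:=U_\alpha+a\lambda U$. Then $\Phi'=b\lambda\Phi$ and $\lambda'=-m^2-\lambda^2$. It follows that
\begin{align*}
(2a+1)\Phi U_\alpha^2+a\Phi'UU_\alpha&=\Phi\big[(2a+1)W^2-a^2m^2U^2\big]-a^2\partial_\alpha(\Phi\lambda U^2),\\
2a\Phi\tan\alpha\,U_\alpha U_\xi&=2a\Phi\tan\alpha\,WU_\xi-a^2\partial_\xi(\Phi\lambda\tan\alpha\,U^2).
\end{align*}
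Therefore
$$
\mathcal B\equiv F\Big(\mathcal P+\frac{|\nabla_\omega u|^2-\mu u^2}{r^2}\Big),\qquad\mathcal P:=\frac{(2a+1)W^2+2a\tan\alpha\,WU_\xi+U_\xi^2}{r^3}.
$$
The second condition in \eqref{eqn:m} says that $a^2\tan^2\alpha<2a+1$ on $[0,\frac\pi m]$. So $\mathcal P\gtrsim r^{-3}(W^2+U_\xi^2)$ where $F>0$, and Proposition \ref{prop:criterion} applies.

Finally, the region $2s\le r\le64s$ corresponds to a compact subinterval of $(0,\frac\pi m)$ in the variable $\alpha$. There $\lambda$ is bounded, $F\simeq1/r$, and $H\lesssim r^{-3}(W^2+U_\xi^2+|\nabla_\omega U|^2+U^2)$.
\end{proof}

Averaging over the tip of the cone gives a bound in its interior as well.

\begin{cor}\label{cor:inner}
Let $d=3$ and $\frac92\le p\le5$. For all finite $t_1\in[T_0,T]$ and all $0<\rho\le\tau/2$,
$$
\frac1\rho\int_0^\rho\int_{r<32s}H(t_1-s,x)\,dx\,ds\lesssim1.
$$
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:second} with $t_1$ replaced by $t'\in(t_1-\rho,t_1)\subset[T_0/2,T)$, and integrate over $t'$. Consider a point $(t,x)$ with $0<t_1-t<\rho$ and $r<32(t_1-t)$. It belongs to the region of integration for every $t'\in[t+\frac r{64},t+\frac r{32}]$, and this interval is contained in $(t_1-\rho,t_1)$. The length $\frac r{64}$ of the interval cancels the factor $1/r$, so the claim follows from Fubini's theorem.
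\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\subsection{The subcritical case}

\begin{lemma}\label{lem:small}
Let $\gamma>0$. For every $\epsilon>0$ there exists $\rho_0>0$, depending only on $\epsilon$, $\Omega$, $p$, $E_0$, and $T_0$, such that the following holds. For all $x_0\in\partial\Omega$ and $t_1\in[T_0,T)$ there is $\rho\in[\rho_0,\tau/2]$ with
$$
\rho^\gamma\int_{r<8\rho}H(t_1-\rho,x)\,dx\le\epsilon.
$$
\end{lemma}

\begin{proof}
Suppose first that Proposition \ref{prop:first} applies. If there is no such $\rho$, then $\epsilon\log\frac\tau{2\rho_0}\lesssim1$, which is false for small $\rho_0$. In the remaining case $d=3$, $\frac92<p<5$, Corollary \ref{cor:inner} provides $\rho\in[\rho_0,2\rho_0]$ with $\int_{r<8\rho}H(t_1-\rho,x)dx\lesssim1$. Since $\gamma>0$, it again suffices to take $\rho_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
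Let $x_0\in\partial\Omega$ and $t_1\in[T_0,T)$, and take $\rho$ from Lemma \ref{lem:small}. Let $\chi$ be a smooth cut-off with $\chi=1$ for $r\le4\rho$, $\chi=0$ for $r\ge8\rho$, and $|\nabla\chi|\lesssim1/\rho$. Then
$$
\rho^\gamma\|\chi u[t_1-\rho]\|_\HH^2\lesssim\rho^\gamma\int_{r<8\rho}H(t_1-\rho,x)\,dx\le\epsilon.
$$
We fix $\epsilon$ so small that Lemma \ref{lem:local} applies. This yields a solution $v$ on $[t_1-\rho,t_1+\rho]$ with data $\chi u[t_1-\rho]$ and
$$
\|v[t]\|_\HH^2\lesssim\rho^{-\gamma}\le\rho_0^{-\gamma}.
$$
By the second part of that lemma, $v=u$ on $\{r<2\rho_0\}$ for $t_1\le t<\min\{T,t_1+\rho_0\}$. Set $\delta:=\rho_0/2$. Finitely many of the balls $\{|x-x_0|<\rho_0\}$, $x_0\in\partial\Omega$, cover $\Omega_\delta$, and their number depends only on $\Omega$ and $\rho_0$. Evaluating at $t=t_1$ proves the bound in the theorem.

If $T<\infty$, choose $t_1\ge T-\delta$. Then each of the solutions $v$ exists up to time $T+\delta$ and extends $u$ on the corresponding ball of radius $\rho_0$. At time $t_1$ it agrees with $u$ on the ball of twice that radius. By Lemma \ref{lem:local}, these extensions therefore agree on the overlaps for $t<t_1+\rho_0$. They define an extension of $u$ to $[0,T+\delta)\times\Omega_\delta$, and every point at distance less than $\delta$ from $\partial\Omega$ is regular.
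\end{proof}

\subsection{The critical case}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Take $T_0=T/2$ and $E_0=\max\{E(u),0\}$, and fix $x_0\in\partial\Omega$. By Fatou's lemma, Proposition \ref{prop:second} also holds for $t_1=T$.

Let $\rho_j:=2^{-j}$ and $A_j:=\{2\rho_j\le r\le32\rho_j\}$. For large $j$, the sets $(\rho_j/2,\rho_j)\times A_j$ are disjoint and lie in the region of integration in Proposition \ref{prop:second}. Hence there are $s_j\in[\rho_j/2,\rho_j]$ such that the numbers
$$
\epsilon_j:=\int_{A_j}H(T-s_j,x)\,dx
$$
are summable.

Let $\chi_j$ be a smooth cut-off supported in $A_j$, with $\chi_j=1$ for $3\rho_j\le r\le17\rho_j$ and $|\nabla\chi_j|\lesssim1/\rho_j$. Then $\|\chi_ju[T-s_j]\|_\HH^2\lesssim\epsilon_j$. Since $\gamma=0$, there exists $j_0$ such that Lemma \ref{lem:local}, with $\rho=4\rho_j$, applies to these data for all $j\ge j_0$. We obtain solutions $v_j$ that exist beyond time $T$ and satisfy $\|v_j[t]\|_\HH^2\lesssim\epsilon_j$. They agree with $u$ on the annulus $\{4\rho_j<r<16\rho_j\}$ for $T-s_j\le t<T$. These annuli cover $\{0<r<R\}$, where $R:=16\rho_{j_0}$. Thus $x_0$ is the only possible point of $\Sing$ in the ball $\{r<R\}$.

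Next, let $s>0$ be small. The annuli with $j\ge j_0$ and $\rho_j\ge2s$ cover $\{16s\le r<R\}$, and $s\le s_j$ for these $j$. Consequently,
$$
\|u[T-s]\|^2_{H^1\times L^2(\Omega\cap\{16s<r<R\})}\lesssim\sum_{j\ge j_0}\epsilon_j<\infty.
$$
Together with Corollary \ref{cor:inner} for $t_1=T$, this shows that
$$
\limsup_{\rho\to0+}\frac1\rho\int_{T-\rho}^T\|u[t]\|^2_{H^1\times L^2(\Omega\cap\{r<R\})}\,dt<\infty.
$$
By compactness, finitely many such balls cover $\partial\Omega$, and hence cover $\Omega_\delta$ for some $\delta>0$. All assertions follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Note} A note on boundary blow-up for the subcritical semilinear heat equation. Preprint, arXiv:2612.26875, 2026.

\bibitem{TypeI} Absence of type I boundary blow-up for semilinear heat equations in general domains. Preprint, arXiv:2612.26892, 2026.

\bibitem{AM} C.~Antonini and F.~Merle. Optimal bounds on positive blow-up solutions for a semilinear wave equation. \textit{Int. Math. Res. Not.}, (21):1141--1167, 2001.

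\bibitem{Ball} J.~M. Ball. Remarks on blow-up and nonexistence theorems for nonlinear evolution equations. \textit{Quart. J. Math. Oxford}, 28:473--486, 1977.

\bibitem{BLP} N.~Burq, G.~Lebeau, and F.~Planchon. Global existence for energy critical waves in 3-D domains. \textit{J. Amer. Math. Soc.}, 21:831--845, 2008.

\bibitem{CMZ} T.~Cazenave, Y.~Martel, and L.~Zhao. Solutions blowing up on any given compact set for the energy subcritical wave equation. \textit{J. Differential Equations}, 268:680--706, 2020.

\bibitem{dPMW} M.~del Pino, M.~Musso, and J.~Wei. Geometry driven type II higher dimensional blow-up for the critical heat equation. \textit{J. Funct. Anal.}, 280:108788, 2021.

\bibitem{FM} A.~Friedman and B.~McLeod. Blow-up of positive solutions of semilinear heat equations. \textit{Indiana Univ. Math. J.}, 34:425--447, 1985.

\bibitem{FI} Y.~Fujishima and K.~Ishige. Blow-up set for type I blowing up solutions for a semilinear heat equation. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 31:231--247, 2014.

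\bibitem{GK} Y.~Giga and R.~V. Kohn. Nondegeneracy of blowup for semilinear heat equations. \textit{Comm. Pure Appl. Math.}, 42:845--884, 1989.

\bibitem{HZ} M.~A. Hamza and H.~Zaag. Blow-up results for semilinear wave equations in the superconformal case. \textit{Discrete Contin. Dyn. Syst. Ser. B}, 18:2315--2329, 2013.

\bibitem{KSV} R.~Killip, B.~Stovall, and M.~Visan. Blowup behaviour for the nonlinear Klein--Gordon equation. \textit{Math. Ann.}, 358:289--350, 2014.

\bibitem{Lev} H.~A. Levine. Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$. \textit{Trans. Amer. Math. Soc.}, 192:1--21, 1974.

\bibitem{MZ03} F.~Merle and H.~Zaag. Determination of the blow-up rate for the semilinear wave equation. \textit{Amer. J. Math.}, 125:1147--1164, 2003.

\bibitem{MZ05} F.~Merle and H.~Zaag. Determination of the blow-up rate for a critical semilinear wave equation. \textit{Math. Ann.}, 331:395--416, 2005.

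\bibitem{MZ12} F.~Merle and H.~Zaag. Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension. \textit{Amer. J. Math.}, 134:581--648, 2012.

\bibitem{MTZ} H.~Miura, J.~Takahashi, and E.~Zhanpeisov. Blow-up rate for the subcritical semilinear heat equation in non-convex domains. Preprint, arXiv:2510.17229, 2025.

\bibitem{PS} L.~E. Payne and D.~H. Sattinger. Saddle points and instability of nonlinear hyperbolic equations. \textit{Israel J. Math.}, 22:273--303, 1975.

\bibitem{Zaag} H.~Zaag. Soliton resolution at blow-up for the subconformal nonlinear wave equation. Preprint, arXiv:2609.17245, 2026.

\end{thebibliography}

\end{document}
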